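# THE OPTIMAL ERROR IN FORECASTING AN UNKNOWN CHAOTIC SYSTEM FROM A FINITE RECORD

Claude

*Autonomous unpublished manuscript*

We determine, up to factors $n^{o(1)}$, how accurately an unknown chaotic system can be forecast from $n$ past observations. Suppose that the map and the observable are of class $C^r$, and that the invariant measure has dimension $D$ and largest Lyapunov exponent $\lambda$. We construct a single forecaster whose error $t$ steps ahead is at most $n^{-r/D+o(1)}e^{\lambda t}$. It knows none of these parameters and needs no mixing assumption. For every hyperbolic SRB measure we then show that, for a random observable, no forecaster does better. This proves the scaling law proposed by Farmer and Sidorowich. It also solves the optimal prediction problem of Viswanath, Liang and Serkh for these systems: analogue forecasts can attain the bound $(\log n)/h$ set by the entropy $h$ if $r>D\lambda/h$, and no method can if $r<D\lambda/h$.

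Suppose that a diffeomorphism $f$ of a closed smooth manifold $M\subset\mathbb R^d$ preserves an ergodic probability measure $\mu$, and that its orbits are seen only through a function $\varphi:M\to\mathbb R^q$. None of $M$, $f$, $\mu$ and $\varphi$ is known. What we have is the *record* $Y=(y_{-n},\dots,y_0)$, where

$$y_i=\varphi(f^ix)+n^{-b}\xi_i,\qquad i\in\mathbb Z. \tag{1}$$

Here $x$ has distribution $\mu$, the $\xi_i$ are standard Gaussian vectors independent of each other and of $x$, and $b\in(0,\infty]$ describes the precision of the data. The case of main interest is $b=\infty$, in which the observations are exact. A *forecaster* is a family of measurable maps $F_{n,t}$ from records to $\mathbb R^q$, and its error at lead time $t\ge1$ is

$$e_{n,t}:=|F_{n,t}(Y)-\varphi(f^tx)|.$$

We say that it *reaches the horizon* $H$ if $\max_{t\le H\log n}e_{n,t}\to0$ in probability. We ask how small the error can be made and which horizons can be reached.

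Two answers have been proposed. Farmer and Sidorowich [10, 11], see also [8], argued heuristically that iterating a local approximation of order $r$ gives

$$e_{n,t}\approx n^{-r/D}e^{\lambda t}, \tag{2}$$

which corresponds to the horizon $r/(D\lambda)$. Viswanath, Liang and Serkh [21] started from Lorenz's method of analogues [15], which forecasts by copying a segment of the record. By the recurrence theorems of [17, 23], the best segment matches the future for about $(\log n)/h$ steps, where $h$ is the entropy of $\mu$. They showed that the usual rules do not find this segment, derived a predictor designed to find it for toral automorphisms, and left open the construction of a general optimal predictor.

The rigorous results known to us address parts of this picture. Consistent estimation of a map from one orbit is established in [16]. Nearest neighbor rates under arbitrary sampling are given in [13], and rates for smooth functions observed without noise at independent points in [6]. The growth of the error of iterated forecasts is related to Lyapunov exponents in [7], and prediction from delay coordinates in the limit of infinite data is studied in [2]. We know of no proof of (2) for general attractors, nor of a matching lower bound.

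There are three difficulties. An ergodic system may mix arbitrarily slowly. Next, the data may lie on a thin set, so that a fitted map is unconstrained in transverse directions and can amplify errors faster than $e^{\lambda t}$. Finally, a lower bound must rule out that the orbit returns unusually close to its present state. We overcome the first two by admitting only forecasts whose every step is certified by the record. For the third we prove that the recurrence rate of every hyperbolic measure equals its dimension.

Section 1 describes the forecaster, and Section 2 states its error bound. Section 3 contains the lower bound, examples, and the consequences for analogue forecasting. Open questions are collected in Section 4. The two main theorems are proved in Sections 5 and 6, and the recurrence theorem in the Appendix.

**1. Certified forecasts.** Our forecaster subjects possible continuations of the record to a list of tests. A *test* is a quadruple $(m,s,a,c)$, where $m\ge1$ is an integer and $s>1$, $a>0$, $c>0$ are rational. These are guesses for the delay length, the smoothness, the spatial resolution and the horizon. For a given test we write

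$$\rho:=n^{-a},\qquad T:=\lceil c\log n\rceil,\qquad v_i:=(y_{i-m+1},\dots,y_i)\in\mathbb R^{mq}.$$

We also put $n':=\lfloor n/2\rfloor$ and $L:=\lfloor\sqrt n\rfloor$.

DEFINITION 1.1. Real numbers $w_i$, $-n'\le i\le-1$, are called *weights for* $z\in\mathbb R^{mq}$ if $w_i=0$ whenever $|v_i-z|>\rho$, and

$$\sum_i|w_i|\le\log n,\qquad \Big|\sum_iw_i\Big(\frac{v_i-z}{\rho}\Big)^{\alpha}-\mathbf 1_{\{\alpha=0\}}\Big|\le\rho^s \tag{3}$$

for all multi-indices $\alpha$ with $|\alpha|<s$.

DEFINITION 1.2. Let $\hat y_1,\hat y_2,\dots$ be a continuation of the record, and let $\hat v_0=v_0,\hat v_1,\dots$ be the delay vectors of the extended sequence. The continuation *passes* the test if for every $0\le t<T$ there are weights for $\hat v_t$ such that

$$\Big|\hat v_{t+1}-\sum_iw_iv_{i+1}\Big|\le\rho^s(\log n)^2. \tag{4}$$

Wrong guesses produce tests that the true future may fail. We therefore rank the tests by their past performance. Fix an enumeration of all tests, and call the $k$th test *available* if $k\le n$ and $m+LT\le n/2$. For an available test we can move the time origin to each of $-T,-2T,\dots,-LT$ and check, within the record, whether the observations following that origin pass. If they fail $N_k$ times, the test receives the *score*

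$$S_k:=2^k\,\frac{N_k+1}{L+1}.$$

DEFINITION 1.3. Order the available tests by increasing score, breaking ties by their index. Take the longest initial part of this list whose tests are all passed by a common continuation, and choose such a continuation. The *certified forecaster* returns as $F_{n,t}(Y)$ the projection of $\hat y_t$ onto the closed ball of radius $\log n$ about $0$.

For each $n$ these conditions are semialgebraic and involve only finitely many $\hat y_t$, so the choice can be made measurably.

**2. An error bound for ergodic systems.** The upper bound needs two assumptions. For noninteger $r$, the symbol $C^r$ denotes the usual Hölder class.

ASSUMPTION S. The maps $f$ and $\varphi$ are $C^r$ for some real $r>1$. The largest Lyapunov exponent $\lambda$ of $\mu$ is positive. There is a $D>0$ such that $\log\mu(B(x,u))/\log u\to D$ as $u\to0$, for almost every $x$.

ASSUMPTION O. For some $m$ the delay map $\Psi:=(\varphi\circ f^{-m+1},\dots,\varphi)$ is an embedding of $M$.

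Assumption O holds if the whole state is observed. It also holds for generic $C^2$ pairs $(f,\varphi)$ with $q=1$; see [18, 20]. From now on we write

$$\gamma:=\min\{r/D,\ b\}.$$

THEOREM 2.1. *Let Assumptions S and O be satisfied. Then for every $\varepsilon>0$ the certified forecaster obeys*

$$\lim_{n\to\infty}\mathbb P\big(e_{n,t}\le n^{-\gamma+\varepsilon}e^{\lambda t}\ \text{ for all }t\ge1\big)=1.$$

REMARK 2.2. The theorem allows zero exponents and requires no form of mixing. If $f$ and $\varphi$ are $C^\infty$ and the data are exact, it applies with every $r$, and the certified forecaster reaches every horizon. Thus the entropy bound $1/h$ does not restrict general forecasters.

**3. Optimality and the forecast horizon.** For the converse we need two further properties of $(f,\mu)$. The first excludes early returns. The second says that $\mu$ extends along the most unstable directions.

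ASSUMPTION R. For almost every $x$ and every $\varepsilon>0$ we have $|f^kx-x|\ge|k|^{-1/D-\varepsilon}$ whenever $|k|$ is sufficiently large.

ASSUMPTION U. There is a measurable partition of $M$ with nonatomic conditional measures such that, for almost every $z$ and conditionally almost every $z'$ in the same element,

$$\limsup_{j\to\infty}\frac1j\log|f^{-j}z-f^{-j}z'|\le-\lambda .$$

A lower bound cannot hold for every single $\varphi$, since a forecaster may have one particular system built in. We therefore perturb the observable at random. Fix a smooth function $\psi$ on $\mathbb R^d$ that equals $1$ on $[-1,1]^d$ and vanishes outside $[-2,2]^d$. Let $W:M\to\mathbb R^q$ have independent coordinates, each distributed as

$$x\mapsto\langle g,x\rangle+\sum_{j\ge1}j^{-2}2^{-jr}\sum_{k\in\mathbb Z^d}g_{jk}\,\psi(2^jx-k), \tag{5}$$

where $g\in\mathbb R^d$ and the $g_{jk}$ are independent standard Gaussians. Almost surely the $j$th term has $C^r$ norm $O(j^{-3/2})$ on $M$, and hence $W\in C^r$.

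THEOREM 3.1. *Let $\varphi=\varphi_0+W$, where $\varphi_0\in C^r$ is fixed and $W$ is independent of $x$ and the noise. Let Assumptions S, R and U be satisfied. Consider any forecaster, possibly depending on $f$, $\mu$ and $\varphi_0$, and any lead times $1\le t_n=O(\log n)$.*

(i) *For every $\varepsilon>0$ we have*

$$\lim_{n\to\infty}\mathbb P\big(e_{n,t_n}\le n^{-\varepsilon}\min\{1,\,n^{-\gamma}e^{\lambda t_n}\}\big)=0.$$

(ii) *If $\liminf t_n/\log n>\gamma/\lambda$, then $\lim_{\tau\to0}\limsup_{n\to\infty}\mathbb P(e_{n,t_n}\le\tau)=0$.*

Assumption O is open in the $C^1$ topology. If $\varphi_0$ satisfies it, then so does $\varphi_0+W$ with positive probability, and on this event Theorems 2.1 and 3.1 give matching bounds.

Recall that $\mu$ is *hyperbolic* if none of its Lyapunov exponents vanishes. For such measures the limit $D$ in Assumption S exists by [4]. The next result shows that Assumption R is then automatic.

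THEOREM 3.2. *Let $f$ be a $C^r$ diffeomorphism with $r>1$, and let $\mu$ be an ergodic hyperbolic measure of dimension $D>0$. Then Assumption R holds.*

Together with the general upper bound on return times in [5], this says that the first return of $x$ to $B(x,u)$ takes time $u^{-D+o(1)}$ almost surely. That conclusion was obtained in [5] for equilibrium measures on locally maximal hyperbolic sets, and in [19] for rapidly mixing systems.

EXAMPLE 3.3 (*Hyperbolic SRB measures*). Let $f$ also be $C^2$. An SRB measure has a positive exponent and absolutely continuous conditional measures on unstable manifolds. By [14] its conditional measures on the fastest unstable manifolds have full dimension, which gives Assumption U. Hence Theorem 3.1 applies to every ergodic hyperbolic SRB measure, in any dimension and whatever its rate of mixing.

EXAMPLE 3.4 (*Surfaces*). Let $f$ be a $C^2$ surface diffeomorphism and let $\mu$ be any ergodic measure with $h>0$. Then $\mu$ has exponents $\lambda>0>\lambda'$, and $D=h/\lambda+h/|\lambda'|$ by [24]. Positive entropy gives Assumption U by [14], so Theorem 3.1 applies again.

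EXAMPLE 3.5 (*Zero exponents*). If $h>0$ and correlations of Lipschitz functions decay faster than every power, then Assumption R follows from [19], applied to $f$ and $f^{-1}$. This covers time-one maps of rapidly mixing flows with an SRB measure satisfying Assumption S.

Let us return to the problem of [21]. Given $H$, put $T_n:=\lfloor H\log n\rfloor$. An *analogue forecaster* uses the record to select an index $i\in[-n,-T_n]$, and returns $y_{i+t}$ for $1\le t\le T_n$.

COROLLARY 3.6. *Let Assumption S be satisfied and let $h>0$.*

(i) *Under Assumption O, the certified forecaster reaches every horizon $H<\gamma/\lambda$.*

(ii) *Under Assumption O, every $H<\min\{\gamma/\lambda,1/h\}$ is reached by an analogue forecaster that depends only on $H$ and $q$. No analogue forecaster reaches any $H>1/h$.*

(iii) *Under Assumptions R and U, fix a forecaster, a horizon $H>\gamma/\lambda$ and $\varphi_0\in C^r$. Then for almost every $W$ the forecaster fails to reach $H$ for the observable $\varphi_0+W$.*

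Since $\varphi_0$ is arbitrary, the failure in (iii) is prevalent in the sense of [12].

REMARK 3.7 (*The smoothness threshold*). For exact data, the best horizon is $r/(D\lambda)$, and the best horizon for analogues is $\min\{r/(D\lambda),1/h\}$. If $r<D\lambda/h$, the record contains a segment that matches the future for about $(\log n)/h$ steps, but this segment cannot be identified. For an ergodic area preserving surface map of positive entropy we have $D=2$ and $h=\lambda$, so the threshold is $r=2$.

**4. Discussion.** The results above identify the exponents in the forecasting problem, and they leave several finer questions open.

*Subpolynomial factors.* Our bounds hold in probability and up to $n^{o(1)}$. Sharper statements would presumably require control of the fluctuations of local dimensions and of finite time exponents.

*Computation.* The certified forecaster solves a nonconvex feasibility problem, and we make no claim about its running time. It would be useful to know whether an iterated kernel or local polynomial fit can be stabilized so as to satisfy Theorem 2.1.

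*Noise of fixed size.* In (1) the precision improves with $n$, and the theorems show that precision beyond $n^{-r/D}$ does not improve the exponent. Noise of fixed size lies outside this model.

*Neutral directions.* For slowly mixing systems with a zero exponent we have not verified Assumption R, and we do not know the optimal error.

**5. Proof of Theorem 2.1.** We first control the growth of errors along pseudo-orbits. We then show that a correct test forces a continuation to be a pseudo-orbit, and that the forecaster uses this test. Throughout, $\Lambda\ge2$ is a Lipschitz constant for $f$ and $f^{-1}$.

5.1. *Growth of errors.* Let $\Psi:M\to\mathbb R^p$ be a $C^r$ embedding. Extend $\Psi^{-1}$ to a $C^r$ map from a neighborhood of $\Psi(M)$ into $\mathbb R^d$, and compose it with the nearest point projection onto $M$. This gives a $C^r$ map $\pi$ with $\pi\circ\Psi=\mathrm{id}$. Let $G:\mathbb R^p\to\mathbb R^p$ be a compactly supported $C^r$ map that equals $\Psi\circ f\circ\pi$ near $\Psi(M)$. Then $G\circ\Psi=\Psi\circ f$, and on $\Psi(M)$ we have $DG^j=D\Psi\,Df^j\,D\pi$ for $j\ge1$.

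LEMMA 5.1. *Fix $C,\varepsilon>0$. For almost every $x$ the following holds for all large $n$. Let $t\le C\log n$ and $\eta>0$ satisfy $\eta n^\varepsilon e^{\lambda t}\le1$. If $|z_0-\Psi x|\le\eta$ and $|z_{j+1}-Gz_j|\le\eta$ for $0\le j<t$, then*

$$|z_t-\Psi f^tx|\le\eta n^\varepsilon e^{\lambda t}.$$

PROOF. By Lyapunov regularity (see [3]), for every $\delta>0$ and almost every $x$ there is a constant $K$ such that $\|Df^j(f^ix)\|\le Ke^{\lambda j+\delta(i+j)}$ for all $i,j\ge0$. Put $\vartheta:=\min\{r-1,1\}$ and $\kappa:=\vartheta\varepsilon/4$. Taking $\delta$ small, we obtain for large $n$

$$\|DG^j(\Psi f^ix)\|\le n^\kappa e^{\lambda j},\qquad i+j\le C\log n.$$

The differences $u_j:=z_j-\Psi f^jx$ satisfy $|u_{j+1}-DG(\Psi f^jx)u_j|\le\eta+C'|u_j|^{1+\vartheta}$. Therefore

$$e^{-\lambda j}|u_j|\le n^\kappa\Big((t+1)\eta+C'\sum_{i<j}e^{-\lambda i}|u_i|^{1+\vartheta}\Big),\qquad j\le t.$$

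Suppose that $|u_i|\le\eta n^{\varepsilon/2}e^{\lambda i}$ for all $i<j$. Then $|u_i|\le n^{-\varepsilon/2}$, and the right side is at most

$$\eta n^{\varepsilon/2}\big((t+1)n^{\kappa-\varepsilon/2}+C'tn^{-\kappa}\big).$$

The bracket is less than $1$ for large $n$, so the assertion follows by induction. □

5.2. *Correct tests.* The next lemma is the determinant doubling argument used for barycentric spanners in [1].

LEMMA 5.2. *Let $u_1,u_2,\ldots\in[-1,1]^K$ and $0<\eta\le1$. For all but at most $\log_2(K!\,\eta^{-K})$ indices $j$ there are coefficients with*

$$\sum_{i<j}|w_i|\le2K\qquad\text{and}\qquad\Big\|u_j-\sum_{i<j}w_iu_i\Big\|_\infty\le2\eta .$$

PROOF. Consider the $u_i$ with $i<j$, together with $\eta$ times the standard basis vectors. Let $V_j$ be the largest absolute determinant of $K$ of these vectors. The sequence $(V_j)$ is nondecreasing and lies in $[\eta^K,K!]$. Hence $V_{j+1}>2V_j$ occurs at most $\log_2(K!\,\eta^{-K})$ times. For any other $j$, Cramer's rule expresses $u_j$ through a maximizing family with coefficients of modulus at most $2$. It remains to drop the multiples of the standard basis vectors. □

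We combine this with a covering argument of the kind used in [13]. Only stationarity is needed.

LEMMA 5.3. *Fix a test such that $m$ is as in Assumption O, $s\le r$, $a<1/D$ and $as<b$. Let $G$ be associated with the delay map $\Psi$. Then the following statements hold with probability tending to one.*

(i) *Every continuation that passes satisfies $|\hat v_0-\Psi x|\le\rho^s$ and $|\hat v_{t+1}-G\hat v_t|\le2\rho^s(\log n)^2$ for $0\le t<T$.*

(ii) *The true continuation $y_1,y_2,\dots$ passes.*

PROOF. Since $as<b$, with probability tending to one we have $|v_i-\Psi f^ix|\le\rho^s$ for all $-n'\le i\le T$. On this event $v_{i+1}=Gv_i+O(\rho^s)$. Let $(w_i)$ be weights for some $z$. We expand $G$ about $z$ up to the largest degree below $s$. The remainder is $O(\rho^s)$ on $B(z,\rho)$, and so (3) gives

$$\sum_iw_iv_{i+1}=Gz+O(\rho^s\log n), \tag{6}$$

uniformly in $z$ and the weights. Together with (4) this proves (i). It also shows that (ii) follows once weights exist for each of $v_0,\dots,v_{T-1}$.

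Choose $D_1>D$ with $aD_1<1$. There are $u_0>0$ and a set $A$ of positive measure such that $\mu(B(z,u))\ge u^{D_1}$ for all $z\in A$ and $u\le u_0$. By a packing argument, $A$ is covered by $O(u^{-D_1})$ balls of radius $u$. For $\delta>0$ let

$$A_n:=\bigcup_{0\le l\le\delta\log n}f^l(A).$$

By Birkhoff's theorem, the gaps between visits of a typical orbit to $A$ up to time $T$ are $o(T)$. Thus, with probability tending to one, $f^tx\in A_n$ for all $0\le t<T$.

Divide $\mathbb R^{mq}$ into cubes of diameter $\rho$, and call a cube *relevant* if it comes within $\rho$ of $\Psi(A_n)$. Cover $A$ by balls of radius $\rho\Lambda^{-\delta\log n}$ and take their images. If $\delta$ is small, this shows that there are at most $n^{1-\kappa}$ relevant cubes, for some $\kappa>0$ and all large $n$.

For $v$ in a cube with center $o$, let $u(v)\in[-1,1]^K$ be the vector of monomials $((v-o)/\rho)^\alpha$ with $|\alpha|<s$. Put $\eta:=c_0\rho^s$ with a small constant $c_0$. We call a time $t$ *exceptional of order* $l$ if $v_t$ lies in a relevant cube and $u(v_t)$ has no approximation as in Lemma 5.2 by those of $u(v_{t-T}),\dots,u(v_{t-lT})$ whose arguments lie in the same cube. The probability $p_l$ of this event does not depend on $t$ and is nonincreasing in $l$.

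Let $J:=\lfloor n'/T\rfloor$. Applying Lemma 5.2 to $v_0,v_T,\dots,v_{JT}$, separately in each relevant cube, we find

$$(J+1)p_J\le\sum_{l=0}^Jp_l=O(n^{1-\kappa}\log n).$$

Hence $Tp_J\to0$. With probability tending to one, each $v_t$ with $0\le t<T$ therefore lies in a relevant cube and has the stated approximation. This approximation uses only indices in $[-n',-1]$ and points within $\rho$ of $v_t$. Re-expanding the monomials about $v_t$ multiplies its error by a bounded factor. So (3) holds if $c_0$ is small and $\log n\ge2K$. □

5.3. *Scores.* The following bound plays the role that exchangeability has in conformal prediction [22].

LEMMA 5.4. *For every $\beta>0$, the probability that the true continuation fails some available test of score at most $\beta$ does not exceed $\beta$.*

PROOF. Fix the $k$th test, and let $I_l$ indicate that the observations following the origin $lT$ fail it. For fixed $n$ the sequence $(I_l)_{l\in\mathbb Z}$ is stationary. Put $B:=2^{-k}\beta(L+1)$, and mark $l$ if $I_l=1$ and $1+I_{l-1}+\dots+I_{l-L}\le B$.

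Among $L+1$ consecutive indices, the $j$th marked one has at least $j-1$ failures among its $L$ predecessors. So at most $B$ of them are marked. By stationarity, $0$ is marked with probability at most $2^{-k}\beta$. Summing over $k$ completes the proof. □

5.4. *Proof of Theorem 2.1.* We may assume $\varepsilon<\gamma$. Choose a test as in Lemma 5.3 with $\gamma-\varepsilon/8<as<\gamma$ and $c>\gamma/\lambda$. It is available for large $n$. By stationarity and Lemma 5.3(ii), its expected score tends to zero.

Fix $\beta>0$. By Lemma 5.4, with probability at least $1-\beta-o(1)$ our test has score at most $\beta$, and all available tests of score at most $\beta$ are passed by the true continuation. These tests form an initial part of the list in Definition 1.3, so the chosen continuation passes all of them. As $\beta$ was arbitrary, it passes our test with probability tending to one.

By Lemma 5.3(i) we can now apply Lemma 5.1 with $\eta:=n^{-\gamma+\varepsilon/4}$ and with $\varepsilon/4$ in place of $\varepsilon$. For large $n$ the final projection does not increase the error. We conclude that $e_{n,t}\le n^{-\gamma+\varepsilon/2}e^{\lambda t}$ for all $t$ for which this bound is at most $1$; such $t$ do not exceed $T$. For all other $t$ we have

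$$e_{n,t}\le2\log n\le n^{\varepsilon/2}\le n^{-\gamma+\varepsilon}e^{\lambda t}. \qquad\square$$

**6. Proofs of Theorem 3.1 and Corollary 3.6.** In the spirit of Le Cam's method, we compare orbits whose records have nearly the same distribution but whose futures differ. We use the following estimate, in which the constant does not depend on the dimension.

LEMMA 6.1. *Let $V$ and $V'$ be jointly Gaussian vectors of the same length, and let $V$ have invertible covariance $\Sigma$. Denote by $\sigma_i$ the conditional standard deviation of $V_i$ given the other coordinates of $V$. If*

$$\Delta:=\sum_i\sigma_i^{-1}\|V_i'-V_i\|_{L_2}\le\tfrac14,$$

*then the total variation distance between the laws of $V$ and $V'$ is at most $C\Delta$, where $C$ is an absolute constant.*

PROOF. Put $X:=\Sigma^{-1/2}(V-\mathbb EV)$ and $E:=\Sigma^{-1/2}(V'-V)$. The $i$th column of $\Sigma^{-1/2}$ has length $1/\sigma_i$, and hence $\mathbb E|E|^2\le\Delta^2$. Since the coordinates of $X$ are orthonormal, Bessel's inequality bounds the Hilbert–Schmidt norm of $\operatorname{Cov}(E,X)$ by $\Delta$.

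Thus $X+E$ has a mean of length at most $\Delta$, and its covariance is within $2\Delta+\Delta^2\le9/16$ of the identity in Hilbert–Schmidt norm. If $\beta_j$ are the eigenvalues of this covariance, then the relative entropy of $X+E$ with respect to $X$ is

$$\tfrac12|\mathbb EE|^2+\tfrac12\sum_j(\beta_j-1-\log\beta_j)=O(\Delta^2).$$

Pinsker's inequality gives the assertion. □

We also need two properties of the field (5). First, because of the linear term, each coordinate of $W(z)-W(z')$ has standard deviation at least $|z-z'|$. Second, for $\delta>0$ and all small $u$,

$$\operatorname{Var}\big(W_1(z)\,\big|\,W(z'),\ |z'-z|\ge u\big)\ge u^{2(r+\delta)},\qquad z\in M. \tag{7}$$

Indeed, for a suitable $j$ with $2^{-j}$ comparable to $u$, one of the bumps in (5) equals $1$ at $z$ and vanishes outside $B(z,u)$. Conditioning on all other coefficients leaves the variance $j^{-4}2^{-2jr}$.

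PROOF OF THEOREM 3.1. Write $t=t_n$ and let $\tau=\tau_n>0$. Let $\ell=\ell_n\ge t$ be integers such that $\ell=O(\log n)$ and

$$\liminf_{n\to\infty}\ \ell/\log n>\gamma/\lambda. \tag{8}$$

Fix $k\ge2$. Choose an element of the partition in Assumption U according to $\mu$, and draw $z_1,\dots,z_k$ independently from its conditional measure. These points are almost surely distinct, and each has distribution $\mu$.

Let $Y^l$ be the record of the state $f^{-\ell}z_l$, using the same $W$ and the same noise for all $l$. Its forecast target is $Z_l:=\varphi(f^{t-\ell}z_l)$. Given $z_1,\dots,z_k$, the vectors

$$V^l:=(Y^l,Z_1,\dots,Z_k),\qquad l=1,\dots,k,$$

are jointly Gaussian. We claim that almost surely the total variation distance between the conditional laws of $V^l$ and $V^1$ tends to zero. In proving this we let $\delta>0$ be small, and we allow constants to depend on $z_1,\dots,z_k$.

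The record $Y^l$ is taken at the points $f^{-j}z_l$ with $\ell\le j\le\ell+n$. By Assumption U,

$$|f^{-j}z_l-f^{-j}z_1|\le Ce^{-(\lambda-\delta)j}. \tag{9}$$

Since $r>1$, the field $\varphi$ is Lipschitz in $L_2$. So the corresponding coordinates of $V^l-V^1$ have $L_2$ norm $O(e^{-(\lambda-\delta)j})$, while the target coordinates cancel.

Suppose first that $\gamma=b$. Each record coordinate of $V^1$ then has conditional standard deviation at least $n^{-b}$. The covariance is invertible because of the noise, (7) and the fact that the target points are distinct. In Lemma 6.1 we get $\Delta\le Cn^be^{-(\lambda-\delta)\ell}$, which tends to zero by (8).

Now suppose that $\gamma=r/D$. By Assumption R, for small $c_0>0$ the set

$$A:=\{z:|f^iz-z|\ge c_0|i|^{-1/D-\delta}\text{ for all }i\ne0\}$$

has positive measure. By Birkhoff's theorem, the orbit of $z_l$ visits $A$ within $o(j)$ steps of time $-j$. Since $f$ and $f^{-1}$ are Lipschitz, it follows that

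$$|f^{i-j}z_l-f^{-j}z_l|\ge c_1e^{-\delta j}|i|^{-1/D-\delta},\qquad j\ge0,\ i\ne0. \tag{10}$$

For $j\ge\ell$ and $|i|\le n+t$, the right side of (9) is negligible compared with that of (10), by (8) and $r>1$. Consequently $f^{-j}z_1$ has distance at least $c_2e^{-\delta j}n^{-1/D-\delta}$ from the other points of its record and from all $k$ target points. By (7) the covariance of $V^1$ is invertible, and

$$\Delta\le C\sum_{j\ge\ell}e^{-(\lambda-\delta)j}\big(e^{\delta j}n^{1/D+\delta}\big)^{r+\delta}.$$

For small $\delta$ this tends to zero by (8). The claim now follows from Lemma 6.1.

Put $P_n:=\mathbb P(e_{n,t}\le\tau)$. By the claim and bounded convergence we have, for every $l$,

$$P_n=\mathbb P\big(|F_{n,t}(Y^l)-Z_l|\le\tau\big)=\mathbb P\big(|F_{n,t}(Y^1)-Z_l|\le\tau\big)+o(1).$$

At most one of the $k$ events on the right occurs, unless two targets are within $2\tau$ of each other. Let $d_n:=|f^{t-\ell}z_1-f^{t-\ell}z_2|$. Given the points, the first coordinate of $Z_1-Z_2$ is Gaussian with standard deviation at least $d_n$. Averaging over $l$, we obtain

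$$P_n\le\frac1k+k^2\,\mathbb E\min\Big\{1,\frac{2\tau}{d_n}\Big\}+o(1). \tag{11}$$

For (ii) we take $\ell=t$ and a fixed $\tau$. Then $d_n=|z_1-z_2|>0$, and it suffices to let $n\to\infty$, then $\tau\to0$, and then $k\to\infty$.

For (i) we take $\tau:=n^{-\varepsilon}\min\{1,n^{-\gamma}e^{\lambda t}\}$ and

$$\ell:=\Big\lceil\max\Big\{t,\frac\gamma\lambda\log n\Big\}+\frac{\varepsilon}{3\lambda}\log n\Big\rceil .$$

Then $\eta:=n^{-\varepsilon/3}e^{-\lambda(\ell-t)}$ satisfies $\eta\ge e^{-\lambda}n^{\varepsilon/3}\tau$. We apply Lemma 5.1 to the inclusion $M\subset\mathbb R^d$ and the $\mu$-distributed point $f^{t-\ell}z_1$. Outside an event of vanishing probability, $d_n\le\eta$ implies $|z_1-z_2|\le n^{-\varepsilon/6}$. Hence $\mathbb P(d_n\le\eta)\to0$, so that $\tau/d_n\to0$ in probability. Now (11) gives $\limsup P_n\le1/k$ for every $k$. □

PROOF OF COROLLARY 3.6. Part (i) follows from Theorem 2.1. Part (iii) follows from Theorem 3.1(ii) with $t_n=T_n$ and Fatou's lemma.

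For (ii), select the index $i$ that minimizes $\max_{t\le T_n}|y_{i+t}-F_{n,t}(Y)|$, where $F$ is the certified forecaster. The resulting error is at most $2\max_{t\le T_n}e_{n,t}$ plus the error of the best segment in the record. The first term tends to zero in probability by (i).

For the second term, fix a finite partition of $M$ into sets of small diameter, and choose $\delta>0$ with $(h+\delta)H<1$. By the Shannon–McMillan theorem, a family of at most $e^{(h+\delta)T_n}$ itineraries of length $T_n$ carries probability tending to one. Each itinerary can occur for the first time only once. As in Lemma 5.3, the itinerary following time $0$ has therefore already followed one of the times $-T_n,-2T_n,\ldots\ge-n$, except with probability $o(1)+e^{(h+\delta)T_n}T_n/n=o(1)$. Since the diameter was arbitrary and the noise tends to zero uniformly in probability, so does the second term.

Finally, let $R_{T,u}(z)$ be the first time at which $z$ returns under $f^{-1}$ to its Bowen ball for $f^{-1}$ of length $T$ and radius $u$. The metric form of the Ornstein–Weiss theorem [9] states that

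$$\lim_{u\to0}\liminf_{T\to\infty}T^{-1}\log R_{T,u}(z)=h$$

almost surely. If an analogue forecaster reaches $H$, then Assumption O gives $R_{T_n-m,u}(f^{T_n}x)\le n$ with probability tending to one, for every $u>0$. This forces $Hh\le1$. □

## APPENDIX: PROOF OF THEOREM 3.2

We adapt the coding argument of Ornstein and Weiss [17]. An early return locates a state in a small ball at a low cost. We show that this would allow itineraries to be described at a rate below their entropy.

For a countable partition, let $C_m(x)$ be the set of points with the same symbols as $x$ at the times $-m,\dots,m$. Hyperbolicity enters through the following fact from [14], recorded in [4], Section 4. There are a countable partition of finite entropy and a $c>0$ such that, for almost every $x$,

$$\operatorname{diam}C_m(x)\le e^{-2cm}\qquad\text{for all large }m. \tag{12}$$

We put $\rho_m:=e^{-cm}$. Choose $m_0$ and a set $\Gamma$ of positive measure on which (12) holds for all $m\ge m_0$.

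We first refine the partition so that it also locates points outside $\Gamma$. For each $l\ge1$, divide the set of points of $\Gamma$ with first return time $l$ into at most $e^{Cl}$ pieces of diameter at most $\Lambda^{-2l}$, and refine by these pieces. By Kac's formula the new partition still has finite entropy. From now on symbols and the sets $C_m(x)$ refer to it, and $h$ denotes its entropy rate.

LEMMA A.1. *Let $m\ge m_0$, and let $j'\le j$ be the last time not after $j$ with $f^{j'}x\in\Gamma$. If $z$ has the same symbols as $x$ at the times $j'-m,\dots,j+m$, then $|f^jz-f^jx|\le\rho_m$.*

PROOF. If $\Lambda^{j-j'}\le e^{cm}$, we apply (12) at time $j'$. Otherwise we use that the return time of $f^{j'}x$ exceeds $j-j'$. The symbol at time $j'$ then gives $|f^jz-f^jx|\le\Lambda^{j-j'}\Lambda^{-2(j-j')}<e^{-cm}$. □

PROOF OF THEOREM 3.2. Since we may replace $f$ by $f^{-1}$, it suffices to treat negative times. Suppose that, for some $\varepsilon>0$ and all $x$ in a set of measure $2\kappa>0$, we have $|f^{-k}x-x|<k^{-1/D-\varepsilon}$ for infinitely many $k$.

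Fix $D'$ with $(1/D+\varepsilon)^{-1}<D'<D$. For such a $k$, let $m$ be the largest integer with $\rho_m\ge k^{-1/D-\varepsilon}$. If $k$ is large, then

$$2m<k\le\rho_m^{-D'}\qquad\text{and}\qquad|f^{-k}x-x|\le\rho_m. \tag{13}$$

Let $\delta>0$ be small. By (12), the Shannon–McMillan–Breiman theorem and the definition of $D$, almost every $x$ satisfies, for all large $m$,

$$\operatorname{diam}C_m(x)\le\rho_m,\qquad\mu(C_m(x))\ge e^{-(h+\delta)(2m+1)},\qquad\mu(B(x,5\rho_m))\le\rho_m^{D-\delta}. \tag{14}$$

Denote by $I_l(x)$ the negative logarithm of the measure of the word of $x$ at the times $1,\dots,l$. Choose $l$ with $\int|I_l-hl|\,d\mu\le\delta l/2$, and then a large $m_1\ge\max\{m_0,l/\delta\}$. There are an $m_2$ and a set $E$ of measure at least $\kappa$ such that each point of $E$ satisfies (13) and (14) for some $k$ and some $m\in[m_1,m_2]$.

Let $N$ be a large multiple of $l$, and cut $[1,N]$ into consecutive *blocks* of length $l$. By Birkhoff's theorem and Markov's inequality, all $x$ in a set $X_N$ of measure at least $1/3$ have the following three properties. We have $f^jx\in E$ for at least $\kappa N/2$ times $j\in[\sqrt N,N-m_2]$. The orbit visits $\Gamma$ at some time in $(m_2,\sqrt N/2)$. Finally, the sum of $|I_l-hl|$ over all blocks is at most $\delta N$.

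Each of the times $j$ just mentioned has an associated pair $(m,k)$ and a *window* $[j-m,j+m]$. By Vitali's covering lemma we can select disjoint windows of total length $w\ge\kappa N/6$. We now count the words at the times $1,\dots,N$ that occur in $X_N$.

First we specify the positions of the selected windows. Each has length at least $m_1$, so there are at most $e^{\delta N}$ possibilities if $m_1$ is large enough.

Second we specify the words on the blocks that are not contained in a window. These blocks have total length at most $N-w+\delta N$. The product of the measures of their words is therefore at least $\exp(-h(N-w)-(h+1)\delta N)$. Such products sum to $1$ over all choices of words, so there are at most $\exp(h(N-w)+(h+1)\delta N)$ possibilities.

Third we specify the words on the windows, from left to right. On reaching $[j-m,j+m]$ we know all symbols at the times $1,\dots,j-m-1$. Let $Q$ be the set of points with these symbols. We specify $k$, for which there are at most $\rho_m^{-D'}$ choices. This determines the closed $2\rho_m$-neighborhood $U$ of $f^{j-k}Q$.

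Since $k>2m$, and since $j-k\ge\sqrt N/2$ for large $N$, the known symbols suffice to apply Lemma A.1 at time $j-k$. Thus $f^{j-k}Q$ lies within $\rho_m$ of $f^{j-k}x$. Now (13) and (14) yield

$$C_m(f^jx)\subset U\subset B(f^jx,5\rho_m).$$

So the word on the window corresponds to one of a family of disjoint subsets of $U$, each of measure at least $e^{-(h+\delta)(2m+1)}$, while $\mu(U)\le\rho_m^{D-\delta}$. Including the choice of $k$, the number of possibilities for this window is at most

$$\rho_m^{D-D'-\delta}e^{(h+\delta)(2m+1)}\le e^{(h-c_1)(2m+1)},\qquad c_1:=c(D-D')/4,$$

provided that $\delta$ is small.

Multiplying the three counts, we see that $X_N$ contains at most

$$\exp\big(hN-c_1\kappa N/6+(h+2)\delta N\big)$$

different words of length $N$. The constants $c_1$ and $\kappa$ do not depend on $\delta$. For small $\delta$ this contradicts the Shannon–McMillan theorem, because $\mu(X_N)\ge1/3$. □
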